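# Penrose's singularity theorem for Lipschitz and Sobolev metrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Penrose's singularity theorem for locally Lipschitz Lorentzian metrics that satisfy the null energy condition in the sense of distributions. More generally, we prove null geodesic incompleteness for continuous metrics of class $W^{1,p}_{\rm loc}$ with $p>n-1$, where $n$ is the spacetime dimension. We assume no bound on the Riemann tensor and no non-branching condition. We also obtain a version for outer trapped surfaces, and Hawking's incompleteness theorem for globally hyperbolic $W^{1,p}_{\rm loc}$ metrics with $p>n$.

## 1. Introduction

### 1.1 The problem and previous results

Penrose [21] proved that a globally hyperbolic $C^2$ spacetime is null geodesically incomplete if it satisfies the null energy condition and has a noncompact Cauchy surface and a closed trapped surface. Hawking and Ellis [14, §8.4] raised the question whether the singularity theorems can be evaded by a drop in regularity. They singled out Lipschitz metrics, which describe thin shells and impulsive gravitational waves.

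The best previous results are the following.

* **Penrose's theorem** was proved for $C^{1,1}$ metrics by Kunzinger, Steinbauer and Vickers [16], and for $C^1$ metrics by Graf [13]. Erös, Minguzzi, Ohanyan and Ohta [10] extended the $C^1$ result to weighted and Finsler spacetimes.
* **Hawking's theorem** was proved for Lipschitz metrics by Calisti, Graf, Hafemann, Kunzinger and Steinbauer [5]; see also [2]. The introduction of [5] leaves the Lipschitz Penrose theorem open.
* **Below Lipschitz regularity**, Kunzinger, Reintjes, Steinbauer and Vega-González [15] proved Hawking's theorem for $g\in W^{1,p}_{\rm loc}$ with $p>2n$, assuming in addition that $\mathrm{Riem}\in L^p_{\rm loc}$.
* Cavalletti, Manini and Mondino proved a **synthetic Penrose theorem** for continuous spacetimes; see their survey [6]. Their energy condition is formulated by optimal transport, with an affine gauge and a measure as additional data. To my knowledge, it has not been derived from the distributional condition for Lipschitz metrics.

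We settle the Lipschitz case, and obtain incompleteness for $C^0\cap W^{1,p}_{\rm loc}$ metrics with $p>n-1$.

### 1.2 Definitions

Let $M$ be a smooth connected manifold of dimension $n\ge3$, and put $m=n-2$. Let $g$ be a Lorentzian metric of signature $(-,+,\dots,+)$ with
$$g\in C^0\cap W^{1,p}_{\rm loc},\qquad n-1<p<\infty .$$
Locally Lipschitz metrics satisfy this for every such $p$. We write $a_\pm=\max(\pm a,0)$.

**Energy condition.** In a chart, $\mathrm{Ric}$ is a sum of $L^1_{\rm loc}$ functions and first derivatives of $L^2_{\rm loc}$ functions. It can be multiplied by $a\in C^0\cap W^{1,2}_{\rm loc}$ using the rule $a\,\partial w=\partial(aw)-w\,\partial a$. Thus $\mathrm{Ric}(X,X)$ is a distribution that depends continuously on $(g,X)\in C^0\cap W^{1,2}_{\rm loc}$. In particular, it does not depend on the chart.

The *null energy condition* (NEC) is that $\mathrm{Ric}(X,X)\ge0$ for all local null vector fields $X$ with the same regularity as $g$. It holds for every distributional vacuum solution. For $C^1$ metrics it follows from Graf's condition by mollifying $X$.

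**Causality.** We call $(M,g)$ *split* if $M=\mathbb R_t\times\Sigma$ smoothly, $\partial_t$ is future timelike, and $g$ is positive definite on $\ker dt$.

Every globally hyperbolic continuous spacetime is split, with $\Sigma$ a Cauchy surface. Indeed, there is a smooth function $t$ with $dt(v)\ge|v|$ for all future causal $v$, where $|\cdot|$ is a complete Riemannian norm ([1, Thm. 3], [17, Thm. 3.12]). The flow of a smooth timelike field $T$ with $dt(T)=1$ then gives the splitting.

**Trapped surfaces.** Let $\iota$ be a spacelike immersion of codimension two, with induced metric $\mathsf g_{AB}$ and future null normal $\ell$. Its expansion is
$$\Theta(\ell)=-\mathsf g^{AB}\,g(\ell,\nabla_{\partial_A}\partial_B\iota). \tag{1}$$
The Christoffel symbols are defined only almost everywhere. So, as proposed in [5], we impose the trapping condition on a thin neighbourhood.

A *$\kappa$-trapped collar*, with $\kappa>0$, is a smooth immersion
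$$\Psi:S\times[-1,1]^2\to M,\qquad (z,a,b)\mapsto\Psi(z,a,b),$$
where $S$ is a closed $m$-manifold, $\partial_a$ is future timelike, and the leaves $S\times\{(a,b)\}$ are spacelike. We require that, at almost every $(z,a,b)$, both future null normals of the leaf satisfy
$$\Theta(\ell)\le-\kappa\,dt(\ell). \tag{2}$$

If $g$ is $C^1$ near a smooth closed trapped surface, a thin tubular neighbourhood is such a collar. One passes to a double cover if this is needed to trivialise the normal bundle.

**Geodesics.** Fix a Borel representative of the connection. A *geodesic* is a $C^1$ curve with locally absolutely continuous velocity that solves the geodesic equation almost everywhere. Our geodesics will spend zero time in any prescribed set of measure zero, so the choice of representative is immaterial.

### 1.3 Results

**Theorem A.** *Let $g\in C^0\cap W^{1,p}_{\rm loc}$ with $p>n-1$. Suppose that $(M,g)$ is globally hyperbolic with a noncompact Cauchy surface, or more generally split with $\Sigma$ noncompact. Suppose that the NEC holds and that there is a $\kappa$-trapped collar.*

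*Let $0<\kappa'<\kappa$, and let $Z\subset M$ have measure zero. Then there is a future null geodesic $\gamma\in W^{2,p}_{\rm loc}([0,s_*);M)$, starting in the collar with $dt(\gamma'(0))=1$, such that:*

1. *$s_*\le (n-2)/\kappa'$;*
2. *$\gamma'([0,s_*))$ lies in no compact subset of $TM$, so $\gamma$ is inextendible as a geodesic;*
3. *$\gamma(s)\notin Z$ for almost every $s$.*

*The vector $\gamma'(0)$ can be taken arbitrarily close to a null normal of a leaf.*

*If $g$ is locally Lipschitz, then $\gamma$ can be taken to be $C^{1,1}_{\rm loc}$ and a geodesic in Filippov's sense [11], and it eventually leaves every compact subset of $M$.*

**Theorem B (outer trapped surfaces).** *In Theorem A, suppose that $\Psi(z,a,b)=(t_0+\epsilon a,\psi(z,b))$, where $\epsilon>0$ and $\psi:S\times[-1,1]\to\Sigma$ is an embedding. Suppose that $\psi(S\times\{0\})$ is the boundary of an open set $\Sigma_+$ with noncompact closure, and that $\psi(z,b)\in\Sigma_+$ exactly when $b>0$. Then it suffices to assume (2) for the null normal with $db(\ell)>0$.*

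**Theorem C (Hawking's theorem).** *Let $(M,g)$ be split, for example globally hyperbolic, of dimension $n\ge2$, with $g\in W^{1,p}_{\rm loc}$ and $p>n$. Suppose that $\mathrm{Ric}(X,X)\ge0$ for all smooth local timelike fields $X$. Let $S$ be a closed $(n-1)$-manifold and $\Psi:S\times[-1,1]_a\to M$ a smooth immersion, with $\partial_a$ future timelike and spacelike leaves. Suppose that the future mean curvature of the leaves is almost everywhere bounded above by a negative constant. Then there is a future inextendible timelike geodesic of finite length.*

Compared with [15], Theorem C removes the hypothesis on the Riemann tensor and lowers $p>2n$ to $p>n$. The papers [5, 15] also bound the time separation and treat spacetimes without a global causality assumption. We do not address those two statements.

For non-Lipschitz metrics, conclusion 2 of Theorem A allows the velocity to become unbounded inside a compact region. The range $2\le p\le n-1$ is not treated.

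### 1.4 Method

Our approach resembles the method used by Nicolas [18] for the characteristic Cauchy problem on rough backgrounds. One solves smooth approximating problems, proves estimates that involve only first derivatives of the metric, and passes to the limit. The second-order smoothing error is controlled by a Friedrichs commutator [18, Prop. 4.1]. We use a similar scheme for the eikonal and Raychaudhuri equations in place of the wave equation.

Section 2 contains the commutator estimate. It is a null, Sobolev version of the Ricci estimate of [5], in the spirit of DiPerna and Lions [9]. It gives the NEC for smooth approximations, up to an error that is small in $L^{p/2}$.

Such an error says nothing about an individual geodesic. We therefore use the generators of the past light cones of a distant observer, which fill the spacetime (Section 3). An estimate modelled on Petersen and Wei [20] bounds their focusing (Section 4).

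An Alexandrov–Bakelman–Pucci argument then shows that a definite volume of generators is initially converging (Section 5). Its form is borrowed from Cabré [4] and Brendle [3]; compare also the contact arguments for horizons in [7]. Finally, an argument of Fuglede type [12] selects generators that converge to a geodesic of $g$ (Section 6).

**Notation.** Fix a complete smooth Riemannian metric $h_\Sigma$ on $\Sigma$, and put
$$h=dt^2+h_\Sigma,\qquad G_0=-dt^2+h_\Sigma .$$
Norms, distances and volumes refer to $h$ unless stated otherwise. Let $D$ be its Levi-Civita connection, so that $D\,dt=0$. For a metric $G$, let $\Gamma_G$ be the tensor $\nabla^G-D$, and put $\Gamma=\Gamma_g$.

## 2. Smoothing the null energy condition

The conditions $G(\partial_t,\partial_t)<0$ and $G|_{\ker dt}>0$ are open and convex, and they imply that $G$ is Lorentzian. So split metrics remain split under convex combinations and under mollification in product charts.

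For a smooth split metric $G$, define the continuous function
$$f_G(x)=\max\{\mathrm{Ric}_G(L,L)_-:\ L\in T_xM,\ G(L,L)=0,\ dt(L)=1\}.$$

**Lemma 1.** *Let $g$ be split and satisfy the NEC, and let $K\subset M$ be compact. There are smooth split metrics $G_\varepsilon$, equal to $G_0$ outside a compact set, such that as $\varepsilon\to0$*
$$\|G_\varepsilon-g\|_{C^0(K)}+\|\Gamma_{G_\varepsilon}-\Gamma\|_{L^p(K)}+\|f_{G_\varepsilon}\|_{L^{p/2}(K)}\to0 .$$

*Proof.* For $0\ne e\in\ker dt$, there is a unique $\lambda>0$ such that $X(G,e)=\partial_t+\lambda e$ is $G$-null. It depends smoothly on $(G,e)$, and every null vector with $dt=1$ arises in this way. In a product chart,
$$\mathcal R(G,e):=\mathrm{Ric}_G\big(X(G,e),X(G,e)\big)=\mathsf A(G,e)\cdot\partial^2G+\mathsf Q(G,e)(\partial G,\partial G), \tag{3}$$
with smooth coefficients $\mathsf A,\mathsf Q$. The NEC gives $\mathcal R(g,e)\ge0$ for each constant unit vector $e$.

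*Step 1: one chart.* Let $g_\varepsilon=g*\rho_\varepsilon$, where $\rho_\varepsilon\ge0$ is a standard mollifier. We work on a compact subset of the chart. Put
$$N_\varepsilon(x)^2=\operatorname*{avg}_{B_\varepsilon(x)}|\partial g|^2,\qquad O_\varepsilon(x)^2=\operatorname*{avg}_{B_\varepsilon(x)}|\partial g-\partial g_\varepsilon(x)|^2 .$$
By Jensen's inequality and continuity of translations, $N_\varepsilon$ is bounded in $L^p$ and $O_\varepsilon\to0$ in $L^p$.

Consider a second-order term $a\,\partial_kw$ of (3), where $w$ is a component of $\partial g$ and $a$ is a component of $\mathsf A(g,e)$. Fix $x$, and let $a_0$ be the corresponding component of $\mathsf A(g_\varepsilon(x),e)$. Write $w_\varepsilon=w*\rho_\varepsilon$. Then
$$\big((a\,\partial_kw)*\rho_\varepsilon\big)(x)-a_0\,\partial_kw_\varepsilon(x)
=-\int\big(w(y)-w_\varepsilon(x)\big)\,\partial_{y^k}\!\big[(a(y)-a_0)\rho_\varepsilon(x-y)\big]\,dy .$$
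The constant $w_\varepsilon(x)$ could be inserted because the bracket has compact support. By the Cauchy–Schwarz and Poincaré inequalities, the right side is bounded in modulus by
$$C\operatorname*{avg}_{y\in B_\varepsilon(x)}|w(y)-w_\varepsilon(x)|\Big(|\partial g(y)|+\frac{|g(y)-g_\varepsilon(x)|}{\varepsilon}\Big)\le C\,O_\varepsilon(x)N_\varepsilon(x).$$

For the quadratic terms, the corresponding difference is at most $CO_\varepsilon N_\varepsilon+o(1)N_\varepsilon^2$, by uniform continuity of $g$. These bounds are uniform in $e$. Since $\mathcal R(g,e)*\rho_\varepsilon\ge0$, we obtain
$$f_{g_\varepsilon}\le CO_\varepsilon N_\varepsilon+o(1)N_\varepsilon^2\to0\quad\text{in }L^{p/2}.$$
We also have $|\partial^2g_\varepsilon|\le CO_\varepsilon/\varepsilon$. Together with the usual mollification estimate, this gives
$$\|g_\varepsilon-g\|_{L^p}=O(\varepsilon),\qquad\|\partial^2g_\varepsilon\|_{L^p}=o(1/\varepsilon). \tag{4}$$

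*Step 2: gluing.* Take finitely many cutoffs $\chi_\mu\ge0$, compactly supported in product charts, whose sum is at most $1$ and equals $1$ near $K$. Let $g^\mu_\varepsilon$ be the mollification in the $\mu$-th chart, and set
$$G_\varepsilon=\sum\chi_\mu g^\mu_\varepsilon+\Big(1-\sum\chi_\mu\Big)G_0 .$$
Only the claim about $f_{G_\varepsilon}$ needs proof. Near $K$, in any product chart, $\mathcal R(G_\varepsilon,e)-\sum\chi_\mu\mathcal R(g^\mu_\varepsilon,e)$ equals
$$\mathsf A(G_\varepsilon,e)\cdot\Big(\partial^2G_\varepsilon-\sum\chi_\mu\partial^2g^\mu_\varepsilon\Big)+\sum\chi_\mu\big(\mathsf A(G_\varepsilon,e)-\mathsf A(g^\mu_\varepsilon,e)\big)\cdot\partial^2g^\mu_\varepsilon$$
plus differences of quadratic terms.

Since $\sum\chi_\mu=1$, the first parenthesis is a sum of terms $\partial\chi_\mu\,\partial(g^\mu_\varepsilon-g)$ and $\partial^2\chi_\mu\,(g^\mu_\varepsilon-g)$. It therefore tends to zero in $L^p$. The second sum is $O(\varepsilon)\,o(1/\varepsilon)$ in $L^{p/2}$ by (4). The quadratic differences tend to zero in $L^{p/2}$, because all the metrics converge to $g$ in $C^0\cap W^{1,p}$.

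Each of these estimates holds with the supremum over $e$ inside the norm. Step 1 now gives the result. ∎

## 3. The past light cones of an observer

In this section $G$ is a smooth split metric that equals $G_0$ outside a compact set. There is a constant $C$ such that future causal vectors satisfy $|v|\le C\,dt(v)$, and such that $\partial_t+e$ is timelike whenever $e\in\ker dt$ and $|e|\le1/C$. Since $h$ is complete, the slices are Cauchy surfaces. Hence $G$ is globally hyperbolic and its causal relation is closed.

We use the following standard fact [19, Ch. 10, Props. 46, 48 and Thm. 51].

**(F)** Let $P$ be a spacelike submanifold or a point, and let $c$ be a causal curve from $P$ to $x$. Then $P$ and $x$ are joined by a timelike curve with the same time orientation, unless $c$ is a null pregeodesic normal to $P$ with no focal point before $x$.

Fix $q\in\Sigma$ and the observer $\sigma(\tau)=(\tau,q)$. Define the arrival time
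$$u(x)=\min\{\tau:\sigma(\tau)\in J^+(x)\}=\inf\{\tau:\sigma(\tau)\in I^+(x)\}.$$
It is finite because $\Sigma$ is connected. The two formulas show that it is both lower and upper semicontinuous. It is nondecreasing along future causal curves and strictly increasing along future timelike curves.

Let $\mathcal N$ be the $n$-manifold of past null vectors that are based on $\sigma$ and lie in the domain of the exponential map. Write $E=\exp|_{\mathcal N}$, and let $\sigma(\tau(v))$ be the base point of $v$. Put
$$\mathcal N_0=\{v\in\mathcal N:u(E(v))=\tau(v)\},\qquad\mathcal N_1=\bigcup_{0<\lambda<1}\lambda\mathcal N_0 .$$
The set $\mathcal N_0$ is closed in $\mathcal N$, and $E(\mathcal N_0)=M\setminus\sigma$ by (F). Monotonicity of $u$ gives $\mathcal N_1\subset\mathcal N_0$. It follows that $\mathcal N_1$ is a countable union of compact sets. The set $\mathcal N_0\setminus\mathcal N_1$ meets each ray at most once, so it has measure zero.

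**Lemma 2.** *The map $E$ is injective on $\mathcal N_1$, and it is a local diffeomorphism at each $v\in\mathcal N_1$. The function $\tilde u=\tau\circ E^{-1}$, defined near $E(v)$, has past null gradient tangent to the geodesics from $\sigma$. It satisfies $\tilde u\ge u$, with equality at $E(v)$.*

*Proof.* Choose $\lambda>1$ with $\lambda v\in\mathcal N_0$. Suppose there were a second null geodesic from $E(v)$ to $\sigma(\tau(v))$, or that these two points were conjugate. Then (F) would give $E(\lambda v)\ll\sigma(\tau(v))$, which is false. So $E$ is injective on $\mathcal N_1$, and $dE_v$ is injective on $\ker d\tau$.

Let $c(s)=\exp(sv)$. If $Y$ is the Jacobi field of a variation through null geodesics, then $G(Y,c')$ is constant. Hence
$$G(dE_v(\xi),c'(1))=d\tau(\xi)\,G(\partial_t,v)\qquad(\xi\in T_v\mathcal N).$$
Since $G(\partial_t,v)>0$, this shows that $\ker dE_v\subset\ker d\tau$. Thus $dE_v$ is invertible. The same identity, at $v$ and at nearby vectors, identifies $\nabla\tilde u$. Finally, $u\circ E\le\tau$ by the definition of $u$. ∎

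Let $\Omega=E(\mathcal N_1)$. Each $x\in\Omega$ is joined to $\sigma(u(x))$ by a unique null geodesic, its *generator*. We parametrise it as $c_x(r)$, with
$$t(c_x(r))=t(x)+r,\qquad 0\le r<u(x)-t(x).$$
It stays in $\Omega$.

Let $L=\nabla\tilde u/dt(\nabla\tilde u)$, so that $\dot c_x=L$. Let $\theta$ be the expansion of the null level sets of $\tilde u$ with respect to $L$. It equals $\Theta(L)$ for every spacelike cross-section of the level set. Let
$$J_x(r)=\exp\int_0^r(\operatorname{div}_GL)(c_x(r'))\,dr' .$$
These objects are Borel in $x$ and smooth along each generator.

Since $dt(L)=1$ and $D\,dt=0$, we have $\nabla_LL=\beta L$ with $\beta=dt(\Gamma_G(L,L))$. The field $-\nabla\tilde u=\omega_0L$ is affinely geodesic, so $\dot\omega_0=-\beta\omega_0$. Its divergence is $\omega_0\theta$. Therefore $\operatorname{div}_GL=\theta+\beta$. Together with the Raychaudhuri equation, this gives
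$$\dot\theta\le\beta\theta-\frac{\theta^2}{m}+f_G,\qquad\dot J=(\theta+\beta)J. \tag{5}$$

For every $r\ge0$ and every Borel function $\varphi\ge0$,
$$\int_{\{x\in\Omega:\ r<u(x)-t(x)\}}\varphi(c_x(r))\,J_x(r)\,dV_G(x)\le\int_M\varphi\,dV_G . \tag{6}$$
To see this, equip the open subset of $\mathcal N$ where $dE$ is invertible with the metric $E^*G$. There $L$ is a smooth vector field. Its forward flow is injective, preserves $\mathcal N_1$, and has Jacobian $J$. Now change variables, and use that $E$ is injective and volume preserving on $\mathcal N_1$.

## 4. Uniform estimates

From now on, assume the hypotheses of Theorem A. Let $U$ be the compact image of the collar, and let
$$V_k=\{x:\operatorname{dist}(x,U)<k\}.$$
By Lemma 1, there are smooth split metrics $g_j$, each equal to $G_0$ outside a compact set, such that
$$\|g_j-g\|_{C^0(V_j)}+\|\Gamma_j-\Gamma\|_{L^p(V_j)}+\|f_j^{1/2}\|_{L^p(V_j)}\le4^{-j}. \tag{7}$$
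Here $\Gamma_j=\Gamma_{g_j}$ and $f_j=f_{g_j}$.

Since $\Sigma$ is noncompact, we can choose observers $\mathbb R\times\{q_j\}$ disjoint from $\overline{V_j}$. We apply Section 3 to $g_j$ and $q_j$. We write $\Omega_j$ for the resulting set and usually omit $j$ from the other objects.

Constants $C_k$ may change from line to line but never depend on $j$. On $\overline{V_k}$, the volume forms of the $g_j$ are uniformly comparable to that of $h$, and future $g_j$-causal vectors satisfy $|v|\le C_k\,dt(v)$.

We now dominate all the errors by one function. By (7), $\Gamma_j\to\Gamma$ almost everywhere. Enlarge $Z$ so that the convergence holds outside $Z$. Choose open sets $Z_j\supset Z$ of volume at most $2^{-jp}$, and define
$$F=1+\sum_j\mathbf 1_{Z_j}+\sum_j2^j\,\mathbf 1_{V_j}\big(|\Gamma_{j+1}-\Gamma_j|+f_j^{1/2}\big).$$
Then $F:M\to[1,\infty]$ is lower semicontinuous, belongs to $L^p_{\rm loc}$, and is infinite on $Z$. At every point of $V_k$, for $j\ge i\ge k$,
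$$|\Gamma_j-\Gamma_i|\le2^{-i}F,\qquad|\Gamma_j|\le C_kF,\qquad f_j\le4^{-j}F^2 . \tag{8}$$

For $x\in U\cap\Omega_j$, put
$$I_{j,k}(x)=\int_0^{u(x)-t(x)}(\mathbf 1_{V_k}F^p)(c_x(r))\,J_x(r)\,dr .$$
Only values $r\le\operatorname{osc}_{V_k}t$ contribute. So (6) and Fubini's theorem give
$$\int_{U\cap\Omega_j}I_{j,k}\le C_k . \tag{9}$$

**Lemma 3.** *If $j\ge k+1$, $x\in U\cap\Omega_j$ and $c_x(r_0)\in\overline{V_k}$, then*
$$\theta_-(c_x(r_0))^{p-1}\,J_x(r_0)\le C_k\,I_{j,k+1}(x). \tag{10}$$
*In particular, for $j\ge2$,*
$$\int_{U\cap\Omega_j}\theta_-^{\,p-1}\le C. \tag{11}$$

*Proof.* By the speed bound, there is $r_k>0$, depending only on $k$, such that the generator stays in $V_{k+1}$ for $r_0\le r\le r_0+r_k$. In particular, it does not reach the observer during this interval.

Put $w=\theta_-$ and $W=w^{p-1}J$. Since $p>2$, the function $W$ is $C^1$. By (5),
$$\dot W\ge J\Big[\Big(\frac{p-1}{m}-1\Big)w^p-p|\beta|\,w^{p-1}-(p-1)f_j\,w^{p-2}\Big].$$
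The first coefficient is positive because $p>n-1=m+1$. By (8) and Young's inequality,
$$\dot W\ge J(c\,w^p-C_kF^p)$$
for some $c>0$.

Let $\zeta=1-(r-r_0)/r_k$. Using Young's inequality again, and $F\ge1$, we get
$$\frac{d}{dr}(\zeta^pW)\ge J\Big(c(\zeta w)^p-\frac p{r_k}(\zeta w)^{p-1}-C_kF^p\Big)\ge-C_kF^pJ .$$
Integration over $[r_0,r_0+r_k]$ gives (10). For (11), take $r_0=0$ and $k=1$, and use (9). ∎

## 5. A definite volume of generators is converging

**Proposition 4.** *For every sufficiently small $\eta>0$ there is $c_\eta>0$ with the following property. For all large $j$, there is a Borel set $A_j\subset U\cap\Omega_j$ of volume at least $c_\eta$ on which $\theta\le-\kappa'$. On $A_j$, the vector $L$ is within $C(\eta+4^{-j})$ of a $g$-null normal $\ell$ of a leaf with $dt(\ell)=1$.*

*Proof.* Constants $C,c$ in this proof depend on neither $\eta$ nor $j$. Write $G=g_j$.

Embed $S$ in the unit ball of some $\mathbb R^d$. Gradients and Hessians on $S$, and the normal spaces $N_zS$, refer to this Euclidean embedding. Consider the parameter set
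$$\mathcal Q=\{(\alpha,b,\xi)\in\mathbb R\times\mathbb R\times\mathbb R^d:\ |\alpha|,|b|<\tfrac12,\ |\xi|<\eta\}$$
and the tilted leaves
$$S_{\alpha,b,\xi}:\quad z\mapsto\Psi(z,\alpha+\xi\cdot z,b).$$
For small $\eta$ and large $j$, these are uniformly $G$-spacelike, and $\partial_a$ is uniformly $G$-timelike.

*Step 1: the contact map.* The function $u$ attains a minimum on each $S_{\alpha,b,\xi}$. Write a minimum point as $E(v)$ with $v\in\mathcal N_0$. By (F), the corresponding geodesic is normal to $S_{\alpha,b,\xi}$.

Let $\mathcal B$ be the set of tuples $(z,a,b,v,\nu)$ with
$$|a|,|b|<1,\qquad v\in\mathcal N,\qquad\Psi(z,a,b)=E(v),\qquad\nu\in N_zS .$$
Since $\Psi$ is a local diffeomorphism, $\mathcal B$ is locally the product of an open subset of $\mathcal N$ with $\mathbb R^{d-m}$. It is therefore a manifold of dimension $d+2$.

Let $L$ be the tangent at $E(v)$ to the geodesic of $v$, normalised by $dt(L)=1$. This depends smoothly on $v\in\mathcal N$. Define $P\in T_zS$ by
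$$P\cdot Y=-\frac{G(L,Y)}{G(L,\partial_a)}\qquad(Y\in T_zS).$$
The tangent vectors of a tilted leaf are $Y+(\xi\cdot Y)\partial_a$. So $L$ is normal to the tilted leaf exactly when $\xi-P\in N_zS$. Define the smooth map
$$\Phi:\mathcal B\to\mathbb R^{d+2},\qquad\Phi=(\alpha,b,\xi),\qquad\xi=P+\nu,\quad\alpha=a-\xi\cdot z .$$

Let $\mathcal C\subset\Phi^{-1}(\mathcal Q)$ be the relatively closed set on which $v\in\mathcal N_0$ and $E(v)$ minimises $u$ on $S_{\alpha,b,\xi}$. We have shown that $\Phi(\mathcal C)=\mathcal Q$.

Let $\mathcal C_1$ be the part of $\mathcal C$ where $v\in\mathcal N_1$. The rest of $\mathcal C$ has measure zero in $\mathcal B$, and $\Phi$ is smooth. Hence $\Phi(\mathcal C_1)$ has full measure in $\mathcal Q$.

By Lemma 2, a point of $\mathcal C_1$ is determined by $(z,a,b,\nu)$, and these variables are local coordinates on $\mathcal B$ near it. Let $K_j\subset U\cap\Omega_j$ be the image of $\mathcal C_1$ in $M$. It is a countable union of compact sets.

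*Step 2: the Jacobian.* Fix a point of $\mathcal C_1$. Since $\partial_a\tilde u>0$, the level sets $\tilde u=\tau$ are locally graphs $a=H(z,\tau,b)$ with $H_\tau>0$. They are orthogonal to $L$, so $P=\nabla_SH$.

Thus $\xi=\nabla_SH+\nu$ and $\alpha=H-\xi\cdot z$. Since $\nu\cdot dz=0$,
$$d\alpha=H_\tau\,d\tau+H_b\,db-z\cdot d\xi .$$
For fixed $\tau$ and $b$, the differential of $(z,\nu)\mapsto\nabla_SH+\nu$ is block triangular. Its diagonal blocks are the identity of $N_zS$ and
$$B=\nabla_S^2H-\nu\cdot\mathrm{II}=\nabla^2_S(H-\xi\cdot z).$$
Here $\mathrm{II}$ is the second fundamental form of $S\subset\mathbb R^d$, and $\xi$ is held fixed in the last expression.

The factor $H_\tau$ cancels when we change back from $\tau$ to $a$. So the Jacobian of $\Phi$ with respect to $dz\,da\,db\,d\nu$ is $|\det B|$.

*Step 3: comparison of expansions.* We have $\tilde u\ge u$, with equality at the contact point. So $\tilde u$ also has a local minimum there on the tilted leaf. This means that $H(z,\tau,b)\le\alpha+\xi\cdot z$ nearby, with equality at the contact point. Hence $B\le0$.

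The surface $z\mapsto\Psi(z,H(z,\tau,b),b)$ is a cross-section of a level set of $\tilde u$, so its expansion is $\theta$. At the contact point it has the same first derivatives as the tilted leaf. Their second derivatives differ by $B_{AB}\partial_a$. Let $\Theta_\xi$ be the $G$-expansion of the tilted leaf along $L$. Then (1) gives
$$\Theta_\xi-\theta=|G(L,\partial_a)|\,\mathsf g^{AB}(-B_{AB})\ge c\,|B| . \tag{12}$$

The 2-jet of the tilted leaf differs by $O(\eta)$ from that of the original leaf through the same point. Normalised null normals depend smoothly on the metric and on the spacelike tangent plane. So $L$ is within $C(\eta+4^{-j})$ of a normalised $g$-null normal $\ell$ of that leaf.

We now compare formula (1) for the two surfaces and use (2). Outside a set of $(z,a,b)$ of measure zero, this gives
$$\Theta_\xi\le-\kappa+\mathcal E_j,\qquad\mathcal E_j:=C'(\eta+4^{-j})(1+|\Gamma|)+C'|\Gamma_j-\Gamma| , \tag{13}$$
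with $C'$ independent of $\eta$ and $j$. By (12) and (13),
$$|\det B|\le C(\mathcal E_j-\kappa-\theta)_+^m$$
almost everywhere on $\mathcal C_1$.

*Step 4: the volume bound.* On $\mathcal C_1$ we have $|\nu|\le|\xi|<\eta$. The volume of $\mathcal Q$ is a constant times $\eta^d$, and $\Psi$ has bounded multiplicity. We apply the area formula [8], integrate in $\nu$, and divide by $\eta^{d-m}$. This gives
$$c_0\,\eta^m\le\int_{K_j}(\mathcal E_j-\kappa-\theta)_+^m , \tag{14}$$
with $c_0>0$ independent of $\eta$ and $j$.

Let $A_j=\{x\in K_j:\theta\le-\kappa'\}$ and $\delta=\kappa-\kappa'$. On $K_j\setminus A_j$, the integrand is at most $(\mathcal E_j-\delta)_+^m$. Since $\mathcal E_j\to C'\eta(1+|\Gamma|)$ in $L^p(U)$,
$$\limsup_{j\to\infty}\int_U(\mathcal E_j-\delta)_+^m\le(C'\eta)^m\int_{U\cap\{C'\eta(1+|\Gamma|)>\delta\}}(1+|\Gamma|)^m .$$
The right side is $o(\eta^m)$ as $\eta\to0$.

So for small $\eta$ and large $j$, the set $A_j$ contributes at least $c_0\eta^m/2$ to (14). Since $p-1>m$, Hölder's inequality and (11) yield
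$$\tfrac12c_0\,\eta^m\le\int_{A_j}(\mathcal E_j+\theta_-)^m\le C\operatorname{vol}(A_j)^{1-m/(p-1)} .$$
This proves the proposition. ∎

## 6. Proof of Theorem A

*Step 1: selecting generators.* Fix a small $\eta$. With the constants $C_k$ of (9),
$$\int_{A_j}\sum_{k\le j}2^{-k}C_k^{-1}I_{j,k}\le1 .$$
By Proposition 4, for large $j$ there is $x_j\in A_j$ at which this sum is at most $1/c_\eta$. After renaming constants,
$$I_{j,k}(x_j)\le C_k\qquad\text{for all }k\le j. \tag{15}$$

Let $\gamma_j(s)$ be the generator from $x_j$, affinely parametrised with $\gamma_j'(0)=L(x_j)$. A prime denotes $d/ds$. Along $\gamma_j$, put
$$\omega=dt(\gamma_j')=\frac{dr}{ds},\qquad\vartheta=\omega\theta,\qquad y=\exp\Big(\frac1m\int_0^s\vartheta\Big).$$
Then $\omega(0)=y(0)=1$ and $\vartheta(0)\le-\kappa'$. From (5) and $\dot\omega=-\beta\omega$ we get
$$\vartheta'\le-\frac{\vartheta^2}m+\omega^2f_j,\qquad y''\le\frac{\omega^2f_j}{m}\,y,\qquad\Big(\frac1\omega\Big)'=\beta,\qquad J=\frac{y^m}{\omega}. \tag{16}$$

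For $v\in T_xM$, let
$$\Lambda(v)=\max\{\operatorname{dist}(x,U),\,dt(v)\}.$$
Then $\Lambda(\gamma_j'(0))=1$. For $2\le k<j$, let $s_{j,k}$ be the first parameter at which $\Lambda(\gamma_j')=k$. This occurs before the generator reaches the observer, because the observer lies outside $\overline{V_j}$.

On $[0,s_{j,k}]$ we have $\gamma_j\in\overline{V_k}$, $\omega\le k$ and $|\gamma_j'|\le C_k$. Since $J\,dr=y^m\,ds$, estimates (15) and (10) give
$$\int_0^{s_{j,k}}F(\gamma_j)^p\,y^m\,ds\le C_k,\qquad\theta_-^{\,p-1}J\le C_k\quad\text{on }[0,s_{j,k}]. \tag{17}$$

*Step 2: focusing.* Fix $k$ and $\delta\in(0,1)$. Suppose that $y\ge\delta$ on an interval $[0,\bar s]\subset[0,s_{j,k}]$. By (8), (17) and $F^2\le F^p$,
$$\int_0^{\bar s}\omega^2f_j\,ds\le\epsilon_j:=C_k\,\delta^{-m}\,4^{-j}.$$
Take $j$ so large that $\epsilon_j\le\kappa'/2$. The first inequality in (16) gives $\vartheta<0$ on $[0,\bar s]$, so $y\le1$ there. The second then gives
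$$y'\le-\frac{\kappa'-\epsilon_j}{m}\qquad\text{on }[0,\bar s]. \tag{18}$$

*Step 3: $y$ stays away from zero.* Suppose that $y$ first reaches $\delta$ at some $\bar s\le s_{j,k}$. At that point, (18) gives
$$\theta_-=\frac{m|y'|}{\omega y}\ge\frac{\kappa'}{2k\delta},\qquad J\ge\frac{\delta^m}{k}.$$
By (17), it follows that $\delta^{m+1-p}\le C_k$, with $C_k$ independent of $\delta$. Since $p>m+1$, we can fix $\delta=\delta_k$ so small that this is false.

Hence, for all large $j$, we have $y>\delta_k$ on the whole interval $[0,s_{j,k}]$. Now (17) and (18) imply
$$\int_0^{s_{j,k}}F(\gamma_j)^p\,ds\le C_k,\qquad\limsup_{j\to\infty}s_{j,k}\le\frac m{\kappa'} . \tag{19}$$
Since $|\beta|\le C_kF$, the third relation in (16) also gives $\omega\ge1/C_k$ on this interval.

*Step 4: the limit curve.* The geodesic equation for $\gamma_j$ reads
$$D_s\gamma_j'=-\Gamma_j(\gamma_j)(\gamma_j',\gamma_j'). \tag{20}$$
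By (8) and (19), the right side is bounded in $L^p(0,s_{j,k})$. So, for each $k$, the stopped curves $s\mapsto\gamma_j'(\min(s,s_{j,k}))$ are equicontinuous and lie in a compact subset of $TM$.

Pass to a diagonal subsequence along which, for every $k$, these curves converge uniformly and $s_{j,k}\to s_k$. The limits are compatible. They define a $C^1$ curve $\gamma$ on $\bigcup_k[0,s_k]$ with
$$\gamma(0)\in U,\qquad dt(\gamma'(0))=1,\qquad\Lambda(\gamma'(s_k))=k .$$
It follows that $0<s_2<s_3<\cdots$. So the domain is $[0,s_*)$, where $s_*=\lim s_k\le m/\kappa'$. This proves conclusions 1 and 2.

The velocity $\gamma'$ is future $g$-null, by (7) and the lower bound on $\omega$. By Proposition 4, $\gamma'(0)$ is within $C\eta$ of a null normal of a leaf.

*Step 5: the limit is a geodesic.* Lower semicontinuity of $F$, Fatou's lemma and (19) give
$$\int_0^{s_k}F(\gamma)^p\,ds\le C_k .$$
Since $F=\infty$ on $Z$, conclusion 3 follows. In particular, $\Gamma_j(\gamma(s))\to\Gamma(\gamma(s))$ for almost every $s$. By (8), for $i>k$,
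$$|\Gamma-\Gamma_i|(\gamma)\le2^{-i}F(\gamma)\qquad\text{a.e. on }[0,s_k]. \tag{21}$$

Take a compact subinterval of $[0,s_k)$ on which $\gamma$ stays in a chart, and write (20) there in integrated form. Replace $\Gamma_j$ by $\Gamma_i$, where $k<i\le j$. By (8) and (19), the error is at most $C_k2^{-i}$.

Since $\Gamma_i$ is continuous, we can let $j\to\infty$. By (21), we can then replace $\Gamma_i$ by $\Gamma$, with a further error of at most $C_k2^{-i}$. Letting $i\to\infty$ shows that $\gamma'$ is locally absolutely continuous and that
$$D_s\gamma'=-\Gamma(\gamma)(\gamma',\gamma')\quad\text{almost everywhere}.$$
The right side is locally in $L^p$, so $\gamma\in W^{2,p}_{\rm loc}$.

*Step 6: Lipschitz metrics.* Suppose that $g$ is locally Lipschitz. At the outset, include in $Z$ all points that are not Lebesgue points of $\Gamma$. Outside $Z$, the norm $|\Gamma|$ is bounded by its local essential supremum. Hence $\gamma\in C^{1,1}_{\rm loc}$.

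At a Lebesgue point, the value of a vector field belongs to the closed convex hull of its essential values on every neighbourhood. Applied to the geodesic spray, this shows that $\gamma$ is a Filippov solution.

Suppose that $\gamma(s)$ has an accumulation point $x_*\in M$ as $s\to s_*$. Then $t(\gamma(s))$ increases to $t(x_*)$. Since $|d\gamma/dt|$ is bounded near $x_*$, the curve converges to $x_*$. Its image is therefore relatively compact.

The geodesic equation now gives $\big|\frac{d}{dt}\log dt(\gamma')\big|\le C$ on a bounded range of $t$. So $\gamma'$ is bounded, which contradicts conclusion 2. Thus $\gamma$ eventually leaves every compact set. ∎

## 7. Proofs of Theorems B and C

**Proof of Theorem B.** Choose $q_j\in\Sigma_+$. Condition (2) was used only in (13), for the null normal close to $L$. The two normalised null normals of a leaf have values of $db$ of opposite signs, bounded away from zero. So it suffices to show that $db(L)>0$ at every contact point $x\in S_{\alpha,b,\xi}$.

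The tilted leaf is a spacelike cross-section of the timelike cylinder
$$\mathcal T=\mathbb R\times\psi(S\times\{b\}),$$
so its null normal $L$ is transverse to $\mathcal T$. The cylinder separates $M$, and the observer lies on the side into which $\partial_b$ points. If $db(L)<0$, the generator must therefore meet $\mathcal T$ again at a later point $x'$, with $u(x')=u(x)$.

Extend $\psi(z,b)\mapsto z$ to a compactly supported smooth map $\hat z:\Sigma\to\mathbb R^d$. The function $t-\epsilon\,\xi\cdot\hat z$ is constant on the tilted leaf. For small $\eta$, uniformly in $j$, it increases strictly along future $g_j$-causal curves in the slab $|t-t_0|\le\epsilon$.

Hence, if $x'$ lies in this slab, it lies on a $t$-line strictly above a point $x''$ of the tilted leaf. The same is true if $x'$ lies above the slab. Then $u(x'')<u(x')=u(x)$, which contradicts the minimality of $u(x)$. ∎

**Proof of Theorem C.** Let $\hat M=M\times\mathbb R_b$ and $\hat g=g+db^2$. This spacetime is split with noncompact slices, and $p>\dim\hat M-1$.

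We check the NEC. Let $\hat X$ be a smooth local field on $\hat M$ whose projection $X$ to $TM$ is timelike. For a test density $\varphi\ge0$,
$$\langle\mathrm{Ric}_{\hat g}(\hat X,\hat X),\varphi\rangle=\int\big\langle\mathrm{Ric}_g\big(X(\cdot,b),X(\cdot,b)\big),\varphi(\cdot,b)\big\rangle\,db\ge0 .$$
Every future $\hat g$-null field of class $C^0\cap W^{1,p}_{\rm loc}$ is locally a limit of such fields in that class: add a small positive multiple of $\partial_t$ and mollify. So $\hat g$ satisfies the NEC.

Consider $\hat\Psi(z,a,b)=(\Psi(z,a),b)$. Its leaves have null normals $\mathbf n\pm\partial_b$, where $\mathbf n$ is the future unit normal of the leaves of $\Psi$. Both expansions equal the mean curvature $-\mathsf g^{AB}g(\mathbf n,\nabla_{\partial_A}\partial_B\Psi)$. So $\hat\Psi$ is a trapped collar.

Apply Theorem A, using the representative of the connection induced from $M$. We obtain a null geodesic $(\gamma(s),b(s))$ on a bounded interval $[0,s_*)$, with initial velocity close to a null normal. Then $b'$ is a nonzero constant, and $\gamma$ is a geodesic with
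$$g(\gamma',\gamma')=-(b')^2<0 .$$
Thus $\gamma$ is timelike and has finite length. Since $b$ and $b'$ are bounded, conclusion 2 shows that $\gamma'$ lies in no compact subset of $TM$. Hence $\gamma$ is inextendible as a geodesic. ∎

## References

1. P. Bernard, S. Suhr, *Lyapounov functions of closed cone fields: from Conley theory to time functions*, Comm. Math. Phys. 359 (2018); arXiv:1512.08410.
2. M. Braun, M. Sálamo Candal, *Comparison theory for Lipschitz spacetimes*, arXiv:2603.24195.
3. S. Brendle, *The isoperimetric inequality for a minimal submanifold in Euclidean space*, J. Amer. Math. Soc. 34 (2021).
4. X. Cabré, *Nondivergent elliptic equations on manifolds with nonnegative curvature*, Comm. Pure Appl. Math. 50 (1997).
5. M. Calisti, M. Graf, E. Hafemann, M. Kunzinger, R. Steinbauer, *Hawking's singularity theorem for Lipschitz Lorentzian metrics*, Comm. Math. Phys. 406 (2025), 207; arXiv:2501.18450.
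6. F. Cavalletti, D. Manini, A. Mondino, *The null energy condition through the lens of optimal transport: smooth and non-smooth spacetimes*, arXiv:2609.16942.
7. P. Chruściel, E. Delay, G. Galloway, R. Howard, *Regularity of horizons and the area theorem*, Ann. Henri Poincaré 2 (2001).
8. L. C. Evans, R. Gariepy, *Measure Theory and Fine Properties of Functions*, CRC Press, 1992.
9. R. DiPerna, P.-L. Lions, *Ordinary differential equations, transport theory and Sobolev spaces*, Invent. Math. 98 (1989).
10. D. Erös, E. Minguzzi, A. Ohanyan, S. Ohta, *The Hawking and Penrose singularity theorems for low regularity Finsler spacetimes*, arXiv:2610.11911.
11. A. F. Filippov, *Differential Equations with Discontinuous Righthand Sides*, Kluwer, 1988.
12. B. Fuglede, *Extremal length and functional completion*, Acta Math. 98 (1957).
13. M. Graf, *Singularity theorems for $C^1$-Lorentzian metrics*, Comm. Math. Phys. 378 (2020); arXiv:1910.13915.
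14. S. Hawking, G. Ellis, *The Large Scale Structure of Space-Time*, Cambridge University Press, 1973.
15. M. Kunzinger, M. Reintjes, R. Steinbauer, I. Vega-González, *The Hawking singularity theorem for Hölder continuous metrics with $L^p$-bounded curvature*, arXiv:2604.27023.
16. M. Kunzinger, R. Steinbauer, J. Vickers, *The Penrose singularity theorem in regularity $C^{1,1}$*, Class. Quantum Grav. 32 (2015), 155010.
17. E. Minguzzi, *Causality theory for closed cone structures with applications*, Rev. Math. Phys. 31 (2019); arXiv:1709.06494.
18. J.-P. Nicolas, *On Lars Hörmander's remark on the characteristic Cauchy problem*, Ann. Inst. Fourier 56 (2006).
19. B. O'Neill, *Semi-Riemannian Geometry*, Academic Press, 1983.
20. P. Petersen, G. Wei, *Relative volume comparison with integral curvature bounds*, Geom. Funct. Anal. 7 (1997).
21. R. Penrose, *Gravitational collapse and space-time singularities*, Phys. Rev. Lett. 14 (1965).
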